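\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\bf On Polyharmonic Problems with Obstacles and Strong Nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use a monotonicity formula to find the optimal interior regularity of minimizers of
\[
\int_\Omega|\nabla^m u|^2,\qquad u(x)\in K,\qquad \Omega\subset\R^n,\quad m\ge2,
\]
where $K$ is a smooth convex body. Minimizers are $C^{1,1}$ for every $K$ if and only if $n\le n_m$, where $n_2=\infty$, $n_3=30$ and $n_m=2m+4$ for large $m$. Above $n_m$ they can be discontinuous. We also prove $C^{1,1}$ regularity for the two-obstacle problem when $n\le n_m$, and we show that the planar $C^2$ theorem of Caffarelli and Friedman for the biharmonic obstacle problem fails in every dimension $n\ge3$. A further consequence of the formula is that the Dirichlet problem for $\Delta^2u+g(u)=f$ has a classical solution in every dimension when $tg(t)\ge0$, with no growth or monotonicity assumption on $g$.
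\end{abstract}

\section{Introduction and main results}

This paper concerns the regularity of solutions of the variational problem
\begin{equation}\label{VI}
\text{minimize }\ \frac12\int_\Omega|\nabla^mu|^2\quad\text{subject to}\quad u(x)\in K(x)\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $m\ge2$ and $K(x)\subset\R^N$ is closed and convex. The choices $K=[\psi,\infty)$ and $K=[\psi_1,\psi_2]$ give the obstacle problem and the two-obstacle problem. For $m=1$ the regularity theory rests on truncation and on the maximum principle. Neither is available for $m\ge2$.

For the biharmonic problem with one obstacle, Frehse \cite{F1,F2} proved that $u\in H^3_{loc}\cap C^{1,1}_{loc}$. Caffarelli and Friedman \cite{CF} showed that $u\in C^2$ when $n=2$, which left open the continuity of the second derivatives for $n\ge3$. One-sided polyharmonic problems were studied by Schild \cite{S}. In all these works it is essential that $(-\Delta)^mu$ has a sign.

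A two-sided constraint destroys this sign, and then even the continuity of $u$ is in question. Caffarelli, Friedman and Torelli \cite{CFT} proved $C^{1,1}$ regularity for the biharmonic two-obstacle problem for $n=2,3$, where continuity follows from the Sobolev embedding. We know of no regularity theorem of this kind for $m\ge3$ and $n>2m$.

The same difficulty appears when the constraint is replaced by a steep potential:
\begin{equation}\label{SL}
(-\Delta)^mu+g(u)=f\ \text{ in }\Omega,\qquad u\in H^m_0(\Omega),\qquad tg(t)\ge0 .
\end{equation}
Classical solutions were found by von Wahl \cite{vW} and Luckhaus \cite{Lu} when $g$ has at most critical growth, and by Tomi \cite{T} for $m=2$ under a monotonicity assumption on $g$. Grunau and Sweers \cite{GS} obtained interior regularity under a one-sided growth condition; see also \cite{GGS}. To our knowledge it has remained open, already for $\Delta^2$, whether the sign condition alone suffices.

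We approach these questions through the monotonicity formula of Luo, Wei and Zou \cite{LWZ} for the triharmonic Lane-Emden equation. In the limit of infinite exponent their formula holds for $7\le n\le30$. We shall see that $30$ is exactly the last dimension in which all solutions of \eqref{VI} with $m=3$ and compact $K$ are continuous.

The critical dimension is defined as follows. For $n>2m$ and $\xi>0$ put
\begin{equation}\label{Theta}
\Theta_{m,n}(\xi)=\sum_{j=0}^{m-1}\big[\arg(2j+i\xi)-\arg(n-2m+2j+i\xi)\big],
\end{equation}
with arguments in $[0,\pi/2]$.

\begin{lemma}\label{nm}
There is $n_m\ge 2m+4$ such that $\Theta_{m,n}<\pi$ on $(0,\infty)$ if and only if $n\le n_m$. We have $n_2=\infty$ and $n_3=30$. Moreover $n_m<\infty$ for $m\ge3$, and $n_m=2m+4$ for all large $m$.
\end{lemma}

The proof is in the appendix. Throughout, $\B(u,w)=\int\nabla^mu\cdot\nabla^mw$.

\begin{definition}
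A map $u\in H^m_{loc}(\Omega;\R^N)$ is admissible if $u(x)\in K(x)$ a.e. It is a solution of \eqref{VI} if it is admissible and $\B(u,v-u)\ge0$ for every admissible $v$ such that $v-u$ has compact support.
\end{definition}

By convexity, solutions are the same as minimizers under compactly supported perturbations. Our first result allows the two obstacles to touch.

\begin{theorem}\label{T1}
Let $n\le n_m$, and let $\psi_1\le\psi_2$ belong to $C^{1,1}(B_1)$. Every solution of \eqref{VI} in $B_1$ with $K=[\psi_1,\psi_2]$ satisfies
\[
\|u\|_{C^{1,1}(B_{1/2})}\le C(m,n)\big(\|\psi_1\|_{C^{1,1}(B_1)}+\|\psi_2\|_{C^{1,1}(B_1)}\big).
\]
\end{theorem}

For vector-valued maps the restriction on the dimension is exact.

\begin{theorem}\label{T2}
Let $N\ge2$. The following are equivalent.
\begin{itemize}
\item[(1)] $n\le n_m$.
\item[(2)] For every compact convex $K\subset\R^N$, all solutions of \eqref{VI} are locally H\"older continuous.
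\item[(3)] For every convex body $K\subset\R^N$ with $C^1$ boundary, all solutions are in $C^{1,1}_{loc}$.
\item[(4)] For every compact convex $K\subset\R^N$, all solutions in $\R^n$ are constant.
\end{itemize}
\end{theorem}

Singularities also occur in the scalar problem.

\begin{theorem}\label{T3}
Let $m=3$ and $n\ge33$, or let $m\ge4$ and $n$ be large enough. Then \eqref{VI} with $K=[-1,1]$ has a radial solution in $\R^n$ that is discontinuous at the origin.
\end{theorem}

The class $C^{1,1}$ cannot be improved, even for one smooth obstacle.

\begin{theorem}\label{T4}
Consider \eqref{VI} in $B_2$ with $K=[\psi,\infty)$.
\begin{itemize}
\item[(1)] If $n\ge2m-1$, there are $\psi\in C^\infty$ and a solution that is not $C^2$ in any neighborhood of the origin.
\item[(2)] If $n=2m-2$ and $\omega$ is any modulus of continuity, there are $\psi\in C^\infty$ and a solution whose Hessian admits no multiple of $\omega$ as a modulus of continuity in any neighborhood of the origin.
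\end{itemize}
\end{theorem}

For $m=2$ this says that Frehse's theorem is optimal for every $n\ge3$, and that the theorem of Caffarelli and Friedman is optimal for $n=2$. Finally, for \eqref{SL} we have the following.

\begin{theorem}\label{T5}
Let $n\le n_m$, let $\Omega$ be a smooth bounded domain, let $f\in L^\infty(\Omega)$, and let $g\in C(\R)$ satisfy $tg(t)\ge0$. Then \eqref{SL} has a solution $u\in\bigcap_{p<\infty}W^{2m,p}(\Omega)$ with
\[
\|u\|_{L^\infty(\Omega)}\le C(m,\Omega)\|f\|_{L^\infty(\Omega)} .
\]
If $f\in C^\alpha(\overline\Omega)$ and $g\in C^\alpha_{loc}(\R)$ with $0<\alpha<1$, then $u\in C^{2m,\alpha}(\overline\Omega)$.
\end{theorem}

\begin{remark}
We do not determine the exact critical dimension of the scalar two-obstacle problem for $m\ge3$. For $m=3$ the undecided dimensions are $31$ and $32$. We make no claim about \eqref{SL} for $n>n_m$.
\end{remark}

\begin{remark}
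For $m=2$ there is another route to continuity under convex constraints, in the spirit of \cite{T,CFT}: if $\Delta^2u+G'(u)=0$ with $G$ convex, then $\frac12(\Delta u)^2+G(u)$ is subharmonic. This device does not cover $m\ge3$ or nonmonotone $g$.
\end{remark}

All the regularity statements above come from one inequality, to which we now turn.

\section{Monotonicity formula for the polyharmonic operator}

Let $d=n-2m\ge1$. For a vector field $X$, the first variation of the energy along $X$ is
\[
S_X(w)=\int\Big(\nabla^mw\cdot[\nabla^m,X\cdot\nabla]w-\frac12(\dv X)|\nabla^mw|^2\Big).
\]
The integrand involves only $\nabla w,\dots,\nabla^mw$, and it is bounded by
\begin{equation}\label{Sbound}
C|\nabla^mw|\sum_{k=1}^m|\nabla^{m+1-k}X||\nabla^kw| .
\end{equation}
If $X$ is smooth and $w\in C_c^\infty$, then $S_X(w)=\B(w,X\cdot\nabla w)$. Given $\theta>0$ and $\e\ge0$, set
\[
\rho_\e=|x|^{2\e-d},\qquad Q_\e(w)=(1-\theta\e)\,\B(w,\rho_\e w)-\theta\,S_{\rho_\e x}(w).
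\]

\begin{theorem}\label{mono}
Let $2m<n\le n_m$. There are $\theta\ge2$ and $c>0$, depending only on $m$ and $n$, such that for $0<\e\le1/\theta$
\begin{equation}\label{key}
Q_\e(w)\ge c\,\e\int|x|^{2\e-n}|w|^2+c\sum_{k=1}^m\int|x|^{2k-n}\big|\nabla^k(|x|^\e w)\big|^2
\end{equation}
whenever $\sum_{k=0}^m\int_{\R^n\setminus\{0\}}|x|^{2k+2\e-n}|\nabla^kw|^2<\infty$.
\end{theorem}

If $w\in W^{m,\infty}(\R^n)$ has compact support, the integrand of $Q_\e(w)$ is at most $C|x|^{m-n}$. Letting $\e\to0$ we obtain the following.

\begin{corollary}\label{cor}
For such $w$,
\[
Q_0(w)\ge c|w(0)|^2+c\sum_{k=1}^m\int|x|^{2k-n}|\nabla^kw|^2 .
\]
\end{corollary}

\begin{remark}
The term $-S_{\rho_0x}$ is the integrated form of the monotonicity formula. Following \cite{LWZ}, put $w^\lambda(x)=w(\lambda x)$ and differentiate $\frac12\int_{B_1}|\nabla^mw^\lambda|^2$ in $\lambda$. The result is the sum of $\int_{B_1}(-\Delta)^mw^\lambda\cdot\pa_\lambda w^\lambda$ and a quadratic form on $\pa B_1$. For $w\in C_c^\infty(\R^n\setminus\{0\})$, the integral of that form over $\lambda\in(0,\infty)$ is $-d^{-1}S_{\rho_0x}(w)$. The idea of \cite{LWZ} is that the form need only be positive modulo exact derivatives in $\lambda$, so that a negative middle coefficient can be absorbed by its neighbors. This is how they extend Blatt's range $n\le20$ \cite{Bl} to $n\le30$. We carry out the same absorption for all $m$ by a Fourier transform in $\log\lambda$. For $m=2$ the formula goes back to Chang, Wang and Yang \cite{CWY}; see also \cite{DDWW}.
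\end{remark}

\begin{remark}
The term $\B(w,\rho_0w)$ is Maz'ya's weighted form \cite{M}. By itself it is positive only for $n\le7$ if $m=2$, and for $n\le2m+2$ if $m\ge3$. Here it supplies control of the homogeneous functions, which the monotonicity formula does not see. The way the two multipliers are combined is that of Popov's criterion in control theory \cite{P}.
\end{remark}

\section{The symbol of $Q_\e$ and the proof of Theorem \ref{mono}}

We first compute the symbol of $Q_\e$ and then estimate its phase.

\subsection{The representation on the cylinder}

Put $t=\log|x|$ and $v=|x|^\e w$. The hypothesis on $w$ says that $v\in H^m(\R\times S^{n-1})$, and both sides of \eqref{key} are continuous on this space. So we may assume that $v$ is smooth with compact support.

If $Y_\ell$ is a spherical harmonic of degree $\ell$, then $(-\Delta)^m(|x|^zY_\ell)=P_\ell(z)|x|^{z-2m}Y_\ell$, where
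\begin{equation}\label{P}
P_\ell(z)=\prod_{j=0}^{m-1}(\ell+2j-z)(\ell+d+2j+z).
\end{equation}
We also have $(1-\theta\e)w-\theta x\cdot\nabla w=|x|^{-\e}(v-\theta v_t)$. Let $\hat v_\ell(\xi)$ be the unitary Fourier transform in $t$ of the component of $v$ of degree $\ell$. By Plancherel's theorem,
\begin{equation}\label{Planch}
Q_\e(w)=\sum_{\ell\ge0}\int_\R\sigma_\ell(\xi)\|\hat v_\ell(\xi)\|^2_{L^2(S^{n-1})}\,d\xi,\qquad
\sigma_\ell(\xi)=\operatorname{Re}\big[(1+i\theta\xi)P_\ell(i\xi-\e)\big].
\end{equation}
The function $\sigma_\ell$ is even, so let $\xi\ge0$. Then
\[
\sigma_\ell(\xi)=|P_\ell(i\xi-\e)|\,(\cos\Phi+\theta\xi\sin\Phi),
\]
where
\[
\Phi=\sum_{j=0}^{m-1}\big[\arg(\ell+\e+2j+i\xi)-\arg(\ell+d-\e+2j+i\xi)\big].
\]

\subsection{The estimate of the phase}

The function $\Theta_{m,n}$ is continuous, and its limits at $0$ and $\infty$ are $\pi/2$ and $0$. Since $n\le n_m$, its supremum $\Theta_*$ lies in $[\pi/2,\pi)$. Consider
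\[
\Theta(z)=\sum_{j=0}^{m-1}\big[\arg(z+2j)-\arg(z+d+2j)\big]
\]
in the first quadrant. This function is bounded and harmonic, and it is continuous up to the boundary except at $z=0$. It vanishes on the real axis and equals $\Theta_{m,n}$ on the imaginary axis. The maximum principle gives $\Theta\le\Theta_*$. For $\e\le1/2$ it follows that
\[
0\le\Phi\le\Theta_* .
\]
Moreover $\Phi\le\pi/2+m\xi$ for all $\ell$, so that $\cos\Phi\ge-m\xi$. If $\ell\ge1$, then $\Phi\le m\xi$.

Choose $\theta=(m+1)/\min\{\sin\frac\pi3,\sin\Theta_*\}$. If $\Phi\le\pi/3$, then $\cos\Phi+\theta\xi\sin\Phi\ge1/2$. If $\Phi>\pi/3$, then $\cos\Phi+\theta\xi\sin\Phi\ge\xi$, and either $\ell=0$ or $\xi\ge1/m$. In every case
\[
\cos\Phi+\theta\xi\sin\Phi\ge\frac1m\min\{1,\ell+\xi\}.
\]
By \eqref{P}, $|P_\ell(i\xi-\e)|\ge c(\ell+\xi)(1+\ell+\xi)^{2m-1}$. Hence
\begin{equation}\label{sig}
\sigma_\ell(\xi)\ge c(\ell+\xi)^2(1+\ell+\xi)^{2m-2},
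\end{equation}
with $c$ independent of $\e$.

We also have $\sigma_\ell\ge c\e$. If $\ell+\xi\ge1$, this is contained in \eqref{sig}. If $\ell=0$ and $\xi\le1$, we note that $\sigma_0$ is an even polynomial with bounded coefficients and that $\sigma_0(0)=P_0(-\e)\ge c\e$. Thus $\sigma_0\ge c\e-C\xi^2$, and we combine this with \eqref{sig}.

\medskip
\noindent{\bf Proof of Theorem \ref{mono}.} By \eqref{Planch} and the two lower bounds for $\sigma_\ell$, the form $Q_\e(w)$ controls $\e\|v\|_{L^2}^2$ and the squared $H^{m-1}$ norm of the gradient of $v$ on the cylinder. In the variable $x$ this is \eqref{key}.\hfill$\Box$

\section{Energy estimates and regularity}

A solution in $\Omega$ is also a solution in $\Omega\times\R^k$ when it is extended independently of the new variables. This follows from Fubini's theorem. Since $n_m\ge2m+1$, we may assume throughout this section that $2m<n\le n_m$.

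We work under the normalization
\begin{equation}\label{H}
\{|y|\le1\}\subset K(x)\subset\{|y|\le R\},\qquad K(x')\subset(1+L|x-x'|)K(x)
\end{equation}
for $x,x'\in\Omega$. Constants depend on $m,n,N,R$ unless stated otherwise. We write $(u)_A$ for the mean of $u$ over $A$.

\subsection{Energy estimates}

\begin{lemma}\label{var}
Assume \eqref{H}. Let $u$ be a solution and let $0\le\varphi\in C_c^\infty(\Omega)$.
\begin{itemize}
\item[(1)] If $y\in K(x)$ for all $x\in\supp\varphi$, then $\B(u,\varphi(u-y))\le0$.
\item[(2)] If $X$ is a smooth vector field with $|X|\le\varphi$, then $|S_X(u)|\le-L\,\B(u,\varphi u)$.
\item[(3)] If $\zeta$ is a smooth map into $\R^N$ with $|\zeta|\le\varphi$, then $|\B(u,\zeta)|\le-\B(u,\varphi u)$.
\end{itemize}
In particular, $\nu=(-\Delta)^mu$ is an $\R^N$-valued Radon measure.
\end{lemma}

\begin{proof}
For small $\tau>0$ the maps
\[
u-\tau\varphi(u-y),\qquad \frac{u(x\pm\tau X)}{1+\tau L\varphi},\qquad (1-\tau\varphi)u\pm\tau\zeta
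\]
are admissible, by convexity and \eqref{H}. Their energies are smooth in $\tau$; for the second map this is seen after a change of variables. The derivatives at $\tau=0$ are nonnegative, which gives the three claims.
\end{proof}

\begin{lemma}\label{energy}
Assume \eqref{H}. If $u$ is a solution and $B_{2r}(x_0)\subset\Omega$, then
\[
\sum_{k=0}^mr^{2k-n}\int_{B_r(x_0)}|\nabla^ku|^2+r^{-d}|\nu|(B_r(x_0))\le C .
\]
\end{lemma}

\begin{proof}
By scaling let $x_0=0$ and $r=1$. Take $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. Put $I_k=\|\eta^k\nabla^ku\|_{L^2(B_2)}$, so that $I_0\le C$. Integration by parts gives $I_k^2\le CI_{k-1}(I_k+I_{k+1})$ for $0<k<m$. Therefore $I_k\le\delta I_m+C_\delta I_0$ for $k<m$ and every $\delta>0$. On the other hand,
\[
\big|\B(u,\eta^{2m}u)-I_m^2\big|\le CI_m\sum_{k<m}I_k,
\]
and $\B(u,\eta^{2m}u)\le0$ by Lemma \ref{var}(1). Hence all the $I_k$ are bounded. The bound on $\nu$ follows from Lemma \ref{var}(3).
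\end{proof}

\subsection{Decay of the scaled energy}

Define
\[
J(x_0,r)=\sum_{k=1}^m\int_{B_r(x_0)}|x-x_0|^{2k-n}|\nabla^ku|^2 .
\]

\begin{lemma}\label{decay}
There are $\vartheta<1$ and $C$ with the following property. If \eqref{H} holds, $u$ is a solution, $B_{4r}(x_0)\subset\Omega$ and $Lr\le1$, then
\[
J(x_0,2r)\le C,\qquad J(x_0,r)\le\vartheta J(x_0,2r)+Lr .
\]
\end{lemma}

\begin{proof}
By scaling let $x_0=0$, $r=1$ and $L\le1$. Put
\[
A=B_2\setminus B_1,\qquad J_A=\sum_{k=1}^m\int_A|x|^{2k-n}|\nabla^ku|^2 .
\]
Then $J_A\le C$ by Lemma \ref{energy}. By \eqref{H} and convexity, the vector $y=(u)_A/(1+4L)$ lies in $K(x)$ for every $x\in B_2$. Poincar\'e's inequality gives
\begin{equation}\label{Poinc}
\|u-y\|^2_{H^m(A)}\le CJ_A+CL^2 .
\end{equation}

Let $\eta\in C_c^\infty(B_2)$ be radial and nonincreasing, with $\eta=1$ on $B_1$. For $0<\e\le1/\theta$ and $i\ge0$ put
\[
\varphi_i(x)=\rho_\e(x)\big(\eta(2^ix)-\eta(2^{i+1}x)\big)\ge0 .
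\]
Then $\sum_i\varphi_i=\rho_\e\eta$ away from the origin. By Lemmas \ref{var} and \ref{energy},
\[
\B(u,\varphi_i(u-y))\le0,\qquad |S_{\varphi_ix}(u)|\le2^{1-i}L\,|\B(u,\varphi_iu)|\le C2^{-i}L .
\]
We sum over $i$. All integrals converge absolutely, by Lemma \ref{energy} and because $\e>0$. We obtain
\begin{equation}\label{sum}
(1-\theta\e)\B(u,\rho_\e\eta(u-y))-\theta S_{\rho_\e\eta x}(u)\le CL .
\end{equation}

For the same reason, $w=\eta(u-y)$ satisfies the hypothesis of Theorem \ref{mono}. In $B_1$ the integrand in \eqref{sum} coincides with that of $Q_\e(w)$. The integrals over $A$ are bounded by \eqref{Poinc}. Thus $Q_\e(w)\le CJ_A+CL$, uniformly in $\e$. Letting $\e\to0$ in \eqref{key} and using Fatou's lemma, we find
\[
J(0,1)\le C_1J_A+C_1L .
\]
This proves the first claim. Since $J_A=J(0,2)-J(0,1)$, the second follows with $\vartheta=C_1/(1+C_1)$, as in Widman's hole-filling argument \cite{W}.
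\end{proof}

If $\Omega=B_1$ and $L\le1$, iteration gives $J(x_0,r)\le Cr^{2\alpha}$ for $|x_0|\le3/4$, $r\le1/16$ and some $\alpha>0$. Since $r^{2-n}\int_{B_r(x_0)}|\nabla u|^2\le J(x_0,r)$, Morrey's Dirichlet growth theorem yields
\begin{equation}\label{Holder}
\|u\|_{C^\alpha(B_{1/2})}\le C .
\end{equation}

\subsection{Bounds for the second derivatives}

Once $u$ is continuous, the constraint is locally one-sided. We can then adapt the potential-theoretic argument of \cite{F2,CF}.

\begin{lemma}\label{C11}
Assume \eqref{H} in $B_1$ with $L\le1$. Suppose that $K$ is a fixed convex body with $C^1$ boundary, or that $K=[\psi_1,\psi_2]$ with $|\nabla^2\psi_i|\le1$. There are $s_0,C>0$, depending also on $K$ in the first case, such that every solution satisfies
\begin{equation}\label{pot}
\|\nabla^2u\|_{L^\infty(B_{s_0})}\le C,\qquad\sup_{x\in B_{s_0}}\int_{B_{s_0}}\frac{d|\nu|(y)}{|x-y|^{d+2}}\le C .
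\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1. The direction of $\nu$.} By continuity, $\nu$ is supported in the contact set $\{x:u(x)\in\pa K(x)\}$. At a contact point $x$, let $e(x)$ be the inner unit normal of $K(x)$ at $u(x)$. By \eqref{Holder} we can fix a small $s>0$, independent of $u$, with the following property. Either there is no contact point in $B_s$, or there is a unit vector $e_0$ such that
\begin{itemize}
\item $|e(x)-e_0|\le1/4$ at every contact point $x\in B_s$;
\item for some $\tau_0>0$, $u(x)+\tau e\in K(x)$ whenever $x\in B_s$, $|e-e_0|\le1/2$ and $0\le\tau\le\tau_0$.
\end{itemize}
For a convex body this follows from the uniform continuity of the normal. For two obstacles it holds with $e_0=\pm1$, because $\psi_2-\psi_1\ge2$.

If there is no contact point, then $u$ is polyharmonic in $B_s$ and we are done. Otherwise the variations $u+\tau\varphi e$ show that $e\cdot\nu\ge0$ in $B_s$ for all $e$ with $|e-e_0|\le1/2$. Hence, for each fixed contact point $x\in B_s$,
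\begin{equation}\label{cone}
e(x)\cdot\nu\ge\tfrac14|\nu|\quad\text{as measures in }B_s .
\end{equation}

{\bf Step 2. The potential on the contact set.} Let $\Gamma=c|x|^{-d}$, with $c>0$, be the fundamental solution of $(-\Delta)^m$. Since $m\ge2$, the kernel $k=-\Delta\Gamma$ is a positive multiple of $|x|^{-d-2}$. It is locally integrable, and $|\nabla^2\Gamma|\le Ck$. Let $\nu_s$ be the restriction of $\nu$ to $B_s$ and let $\mu=|\nu_s|$. Write
\[
u=\Gamma*\nu_s+h .
\]
The map $h$ is polyharmonic in $B_s$, and it is bounded in $L^1(B_s)$ by Lemma \ref{energy}. Thus $\|h\|_{C^2(B_{3s/4})}\le C$.

Fix a contact point $x\in\overline B_{s/2}$ and put $\phi=e(x)\cdot(u-h)$. This function is continuous, and $-\Delta\phi\ge\frac14k*\mu$ by \eqref{cone}. The constraint gives
\[
e(x)\cdot\big(u(x)-(u)_{\pa B_r(x)}\big)\le Cr^2 .
\]
Therefore, for small $r$,
\[
\frac1{4n}\int_0^rt\,(k*\mu)_{B_t(x)}\,dt\le\phi(x)-(\phi)_{\pa B_r(x)}\le Cr^2 .
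\]
As $k*\mu$ is lower semicontinuous, letting $r\to0$ gives $k*\mu(x)\le C$.

{\bf Step 3. The potential everywhere.} Let $\mu'$ be the restriction of $\mu$ to $\overline B_{s/2}$. If $\mu'\ne0$ and $x\in\R^n$, let $x'$ be a nearest point to $x$ in $\supp\mu'$. Then $|x'-y|\le2|x-y|$ for $y\in\supp\mu'$, so
\[
k*\mu'(x)\le2^{d+2}\,k*\mu'(x')\le C .
\]
Also $k*(\mu-\mu')\le C$ in $B_{s/4}$. Since $|\nabla^2u|\le Ck*\mu+|\nabla^2h|$, we get \eqref{pot} with $s_0=s/4$.
\end{proof}

\subsection{Blow-up at the scale of the gap and the proof of Theorem \ref{T1}}

We may assume that $\|\psi_1\|_{C^{1,1}}+\|\psi_2\|_{C^{1,1}}=1$. Let $\gamma=\psi_2-\psi_1\ge0$ and let $x_0\in B_{3/4}$. Taylor's formula gives
\begin{equation}\label{gap}
|\nabla\gamma(x_0)|^2\le C\gamma(x_0),\qquad\gamma(x)\le C\big(\gamma(x_0)+|x-x_0|^2\big).
\end{equation}
Put $r=c_0\gamma(x_0)^{1/2}$, where $c_0$ is a small constant. If $r>0$, let $l$ be the first-order Taylor polynomial of $(\psi_1+\psi_2)/2$ at $x_0$, and set
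\[
\tilde u(x)=\frac4{\gamma(x_0)}(u-l)(x_0+rx),\qquad x\in B_1 .
\]
This is a solution for obstacles that equal $\mp2$ at the origin and have first and second derivatives of size $O(c_0)$. So Lemma \ref{C11} applies with $R=3$ and $L=1$. Scaling back, we get $|\nabla^2u|\le C$ in $B_{s_0r}(x_0)$.

In particular $u$ is continuous in $B_{3/4}\cap\{\gamma>0\}$. Setting $u=\psi_1$ on $\{\gamma=0\}$ makes it continuous in $B_{3/4}$. We claim that
\[
|u(x_0+z)+u(x_0-z)-2u(x_0)|\le C|z|^2\qquad\text{for }x_0\in B_{1/2},\ |z|<1/4 .
\]
For $|z|<s_0r$ this was just shown. For $|z|\ge s_0r$, \eqref{gap} gives $|u-\psi_1|\le C|z|^2$ at all three points, and the claim follows from $\psi_1\in C^{1,1}$. Thus all pure second derivatives of $u$ are bounded in $B_{1/2}$. Since $|u|\le1$, the theorem follows.\hfill$\Box$

\subsection{The proof of Theorem \ref{T2}: the case $n\le n_m$}

We may assume that $K$ is not a point. After passing to its affine hull, translating and dilating, we have \eqref{H} with $L=0$. Then (2) is \eqref{Holder} and (3) is Lemma \ref{C11}. For a solution in $\R^n$ we blow down. Lemma \ref{decay} gives
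\[
J(0,r)\le\vartheta^iJ(0,2^ir)\le C\vartheta^i\qquad\text{for all }i\ge0 .
\]
Hence $u$ is constant, which is (4).\hfill$\Box$

\section{Self-similar solutions}

Let $n>2m$. The solutions in this section are radial and periodic in $t=\log|x|$. If $u=G(t)$, then
\begin{equation}\label{rad}
(-\Delta)^mu=|x|^{-2m}P_0(\pa_t)G\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}
If $G\in C^m$ is periodic, then $u\in H^m_{loc}(\R^n)$. To show that an admissible $u$ is a solution, it suffices to check that
\[
\B(u,\varphi(v-u))\ge0\qquad\text{for all admissible $v$ and all }0\le\varphi\in C_c^\infty(\R^n\setminus\{0\}).
\]
Indeed, by Hardy's inequality, a map in $H^m(\R^n)$ is the $H^m$ limit of its cut-offs at the origin.

\subsection{The proof of Theorem \ref{T2}: the case $n>n_m$}

Since $\Theta_{m,n}(0+)=\pi/2$, there is $\xi>0$ with $\Theta_{m,n}(\xi)=\pi$. By \eqref{P}, $P_0(i\xi)=-\Lambda$ for some $\Lambda>0$. Let $K$ be the closed unit ball and
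\[
u(x)=\big(\cos(\xi\log|x|),\ \sin(\xi\log|x|),\ 0,\dots,0\big).
\]
Then $(-\Delta)^mu=-\Lambda|x|^{-2m}u$. For $|v|\le1$ we get
\[
\B(u,\varphi(v-u))=\Lambda\int\varphi\,|x|^{-2m}(1-u\cdot v)\ge0 .
\]
So $u$ is a discontinuous solution in $\R^n$, and (2), (3), (4) all fail.\hfill$\Box$

\subsection{The proof of Theorem \ref{T3}}

Up to a positive factor, $P_0(\pa_t)=-\pa_t\mathcal L$, where
\[
\mathcal L=\prod_{j=1}^{m-1}\Big(1-\frac{\pa_t}{2j}\Big)\prod_{j=0}^{m-1}\Big(1+\frac{\pa_t}{d+2j}\Big).
\]
Let $h_-$ be the convolution of the functions $2je^{2jt}1_{t<0}$, $1\le j\le m-1$. Explicitly,
\[
h_-(t)=2(m-1)e^{2t}(1-e^{2t})^{m-2}\,1_{t<0}.
\]
Let $h_+$ be the convolution of the functions $be^{-bt}1_{t>0}$, $b=d,d+2,\dots,n-2$. Then $h=h_-*h_+$ solves $\mathcal Lh=\delta_0$. It is a positive, log-concave probability density of class $C^{2m-3}$, and it decays exponentially. For $T>0$ define
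\[
H_T(t)=\sum_{k\in\Z}(-1)^kh(t-kT).
\]
Then $H_T(t+T)=-H_T(t)$ and $\mathcal LH_T=\sum_k(-1)^k\delta_{kT}$.

\begin{lemma}\label{relay}
Suppose that for some $T_0>0$
\begin{equation}\label{ab}
H_{T_0}(0)<0,\qquad\int_{-T}^0H_T>0\quad\text{for all }T\ge T_0 .
\end{equation}
Then the conclusion of Theorem \ref{T3} holds.
\end{lemma}

\begin{proof}
Since $H_T(0)\to h(0)>0$ as $T\to\infty$, there is $T>T_0$ with $H_T(0)=0$. We claim that $H_T$ vanishes only on $T\Z$.

Suppose not. Then $H_T$ has at least three distinct zeros modulo $2T$. By Rolle's theorem, a factor $1+a\pa_t$ does not decrease the number of distinct zeros of a periodic $C^1$ function. Apply all the factors of $\mathcal L$ except $(1-\pa_t/2)(1+\pa_t/d)$. We get a nonzero continuous $T$-antiperiodic function with at least three zeros modulo $2T$. On $[0,T]$ it has the form $c_1e^{2t}+c_2e^{-dt}$, so it has at most one zero there. This is a contradiction.

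By \eqref{ab}, $H_T>0$ on $(-T,0)$. Put $I=\int_{-T}^0H_T$ and
\[
G(t)=-1-\frac2I\int_0^tH_T .
\]
Then $G$ is $T$-antiperiodic, $|G|\le1$ and $G(kT)=(-1)^{k+1}$. Let $u=G(\log|x|)$. By \eqref{rad} there are $c_k>0$ such that
\[
\B(u,\varphi(v-u))=\sum_kc_k\int_{|x|=e^{kT}}\varphi\,\big(1+(-1)^kv\big).
\]
This is nonnegative when $|v|\le1$.
\end{proof}

It remains to verify \eqref{ab}.

\medskip
\noindent{\bf The case $m=3$.} By adding variables it is enough to treat $n=33$. Here $h_-=4(e^{2t}-e^{4t})1_{t<0}$ and $\int e^{-at}h_+=\prod_{b=27,29,31}\frac b{b+a}$. Hence
\[
h(t)=\frac{108}{1155}\big(35e^{2t}-29e^{4t}\big)\quad\text{for }t\le0,\qquad\int_0^\infty h=\frac{48}{1155}.
\]
Since $h$ is log-concave and $h'(0)<0$, it decreases on $[0,\infty)$. Thus $\sum_{k\ge1}(-1)^kh(kT)\le0$. With $q=e^{-2T}$ we obtain
\[
H_T(0)\le\frac{108}{1155}\Big(\frac{35}{1+q}-\frac{29}{1+q^2}\Big).
\]
Choose $T_0$ so that $q=5/12$. The right side is then negative, because
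\[
35\cdot169=5915<5916=29\cdot204 .
\]
For $T\ge T_0$ we have $q\le5/12$, and summing two geometric series gives
\[
1155\int_{-T}^0H_T\ge27\,\frac{1-q}{1+q}\Big(70-29\frac{(1+q)^2}{1+q^2}\Big)-48\ge27\cdot\frac7{17}\cdot12-48>0 .
\]

\noindent{\bf The case $m\ge4$.} Fix $T_0$ so large that $h_-$ is strictly increasing on $(-\infty,-T_0]$ and $\int_{-T_0}^0h_->3/4$. As $n\to\infty$, $h\to h_-$ uniformly, with a uniform bound $h\le Ce^{-|t|}$. Since $h_-(0)=0$,
\[
H_{T_0}(0)\longrightarrow\sum_{k\ge1}(-1)^kh_-(-kT_0)<0 .
\]
Also, for large $n$ and all $T\ge T_0$, we have $\int_{-T}^0H_T\ge2\int_{-T_0}^0h-1>0$. This proves \eqref{ab} and Theorem \ref{T3}.\hfill$\Box$

\section{Solutions with an irregular Hessian}

Here we prove Theorem \ref{T4}. By adding variables we may assume that $n=2m-1$ or $n=2m-2$. In particular $H^m\subset C^0$. Write $x=(x',x'')$ with $x'\in\R^{2m-2}$, where $x''$ is absent if $n=2m-2$. The building block is a very small solution whose Hessian is not small.

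\begin{lemma}\label{block}
Fix $a,b>0$ and let $q_\delta=\delta-b|x'|^2-a|x''|^2$. Let $U_\delta$ minimize $\int|\nabla^mU|^2$ over $\{U\in H_0^m(B_3):U\ge q_\delta\}$. As $\delta\downarrow0$, the contact set $\{U_\delta=q_\delta\}$ shrinks to the origin, and $U_\delta\to0$ in $H^m(B_3)$ and in $C^\infty_{loc}(B_3\setminus\{0\})$. Nevertheless,
\[
\|\nabla^2U_\delta\|_{L^\infty(B_1)}\ge b\qquad\text{for all small }\delta .
\]
\end{lemma}

\begin{proof}
For small $\delta$, a fixed cut-off function multiplied by $\delta$ is admissible. Hence $\|U_\delta\|_{H^m}+\|U_\delta\|_{L^\infty}\le C\delta$. So the contact set lies in $B_{C\sqrt\delta}$, and $U_\delta$ is polyharmonic outside it. This gives the convergence statements.

The measure $\mu=(-\Delta)^mU_\delta\ge0$ is not zero, because $U_\delta(0)\ge\delta$. We claim that it does not charge $Z=\{x'=0\}$. Add an inactive upper obstacle and extend $U_\delta$ to dimension $2m+1$. Then $d=1$, and $Z$ becomes a subspace of dimension $3$. After the rescaling used for Theorem \ref{T1}, \eqref{pot} shows that each point of $Z$ in the domain is the center of a ball $D$ with
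\[
\sup_{x\in D}\int_D|x-y|^{-3}d\mu(y)<\infty .
\]
But $\int_{Z\cap D}|x-y|^{-3}dx=\infty$ for every $y\in Z\cap D$. By Fubini's theorem, $\mu(Z\cap D)=0$, which proves the claim.

Now suppose that $\|\nabla^2U_\delta\|_{L^\infty(B_1)}<b$. Then $U_\delta-q_\delta\ge0$ is strictly convex in $x'$ on $B_1$. It is also even in $x'$, by uniqueness of the minimizer. So it can vanish only on $Z$, and $\mu$ is supported in $Z$. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T4}.} Let $\phi=|x'|^2$ if $n=2m-1$, and $\phi=0$ if $n=2m-2$. For $j\ge1$ put $p_j=2^{-j}e_n$ and $r_j=2^{-j-3}$. Take $\chi_j\in C_c^\infty(B_{2r_j}(p_j))$ with $0\le\chi_j\le1$ and $\chi_j=1$ on $B_{r_j}(p_j)$. These functions have disjoint supports.

Choose $a_j\in(0,1)$ with $\big\|a_j\chi_j|x-p_j|^2\big\|_{C^j}\le4^{-j}$. Next choose $s_j<r_j/2$ with $js_j\le a_j$; in case (2) we also require $j\omega(4s_j)\le a_j$. Set $b_j=1+a_j$ in case (1) and $b_j=a_j$ in case (2). Let $U_j$ be the function of Lemma \ref{block}, translated to $B_3(p_j)$, for the obstacle
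\[
q_j=\delta_j-\phi-a_j|x-p_j|^2 .
\]
We take $\delta_j$ so small that the contact set lies in $B_{s_j}(p_j)$ and
\begin{equation}\label{small}
\|\delta_j\chi_j\|_{C^j}+\|U_j\|_{H^m}+\|U_j\|_{C^{j+3}(\overline B_2\setminus B_{s_j}(p_j))}\le4^{-j}a_j .
\end{equation}
Define
\[
u=\sum_jU_j,\qquad\psi=-\phi+\sum_j\big[\chi_j(q_j+\phi)+(1-\chi_j)U_j\big].
\]
Then $u\in H^m(B_2)$, $\psi\in C^\infty(\overline B_2)$, and
\[
u-\psi=\Big(1-\sum_j\chi_j\Big)\phi+\sum_j\chi_j(U_j-q_j)\ge0 .
\]
Equality holds on the support of each $\mu_j=(-\Delta)^mU_j$. So if $v\ge\psi$ and $v-u$ has compact support, then $\B(u,v-u)=\sum_j\int(v-\psi)\,d\mu_j\ge0$. Thus $u$ is a solution.

By Lemma \ref{block} and \eqref{small}, $|\nabla^2U_j|$ has essential supremum at least $b_j$ in $B_{s_j}(p_j)$ and is at most $b_j/4$ in the rest of $B_2$. The sum of the other $U_i$ is bounded in $C^3(B_{r_j}(p_j))$, uniformly in $j$. Hence, for large $j$, the essential oscillation of $\nabla^2u$ on $B_{2s_j}(p_j)$ is at least $b_j/2$. This is at least $1/2$ in case (1) and at least $j\omega(4s_j)/2$ in case (2).\hfill$\Box$

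\section{Nonlinearities of arbitrary growth}

We now prove Theorem \ref{T5}. Multiplying $u$ by a positive constant changes $g$ within the same class, so we may assume that $\|f\|_\infty\le1$. Constants in this section depend only on $m$ and $\Omega$.

\medskip
\noindent{\bf Step 1. Truncation.} Let $g_i=\max\{-i,\min\{g,i\}\}$ and $G(t)=\int_0^tg_i\ge0$. Let $u$ minimize
\[
\int_\Omega\Big(\frac12|\nabla^mu|^2+G(u)-fu\Big)
\]
in $H_0^m(\Omega)$. Comparison with $0$ gives
\begin{equation}\label{glob}
\|u\|_{H^m}^2+\int_\Omega G(u)\le C .
\end{equation}
We use the following form of the estimates of \cite{ADN}. If $u\in H_0^m(\Omega)$ and $(-\Delta)^mu$ lies in $L^p(\Omega)$ with $2\le p<\infty$, or in $C^\alpha(\overline\Omega)$, then $u$ lies in $W^{2m,p}(\Omega)$ or in $C^{2m,\alpha}(\overline\Omega)$, respectively. Since $g_i$ is bounded, $u\in C^{2m-1}(\overline\Omega)$. So its extension by zero belongs to $W^{m,\infty}(\R^n)$.

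It suffices to prove that $\|u\|_\infty\le C$. For large $i$ we then have $g_i(u)=g(u)$, and the theorem follows.

The proof of this bound is local, and it uses only \eqref{glob} and minimality under compactly supported perturbations. If $n\le2m$, we apply it in $\Omega\times\R^{2m+1-n}$. So we assume that $n>2m$.

\medskip
\noindent{\bf Step 2. A local estimate.} Define
\begin{align*}
F(x_0,r)&=|u(x_0)|^2+J(x_0,r)+\int_{B_r(x_0)}|x-x_0|^{-d}G(u),\\
E(x_0,r)&=\sum_{k=0}^mr^{2k-n}\int_{B_r(x_0)}|\nabla^ku|^2+r^{-d}\int_{B_r(x_0)}G(u).
\end{align*}
Both are finite. We claim that there is $r_0>0$ such that
\begin{equation}\label{FE}
F(x_0,r)\le CE(x_0,2r)+C
\end{equation}
whenever $r\le r_0$ and either $B_{2r}(x_0)\subset\Omega$ or $x_0\in\pa\Omega$.

Let $x_0=0$, and abbreviate $F=F(0,r)$ and $E=E(0,2r)$. In the interior case put $Y=x$. In the boundary case let $Y$ be the image of the radial vector field under a chart centered at $0$ that flattens $\pa\Omega$. Then $Y$ is tangent to $\pa\Omega$, and
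\[
|\nabla^j(Y-x)|\le C|x|^{2-j},\qquad0\le j\le m .
\]
Let $\eta_r(x)=\eta(x/r)$, with $\eta$ as in Lemma \ref{decay}, and put $X=\rho_0\eta_rY$. The equation and the sign condition give the first relation below. Minimality along flows tangent to $\pa\Omega$ gives the second:
\begin{equation}\label{two}
\B(u,\rho_0\eta_ru)\le\int\rho_0\eta_rfu,\qquad S_X(u)=\int G(u)\dv X+\int fX\cdot\nabla u .
\end{equation}
The singular weight is handled by the dyadic partition of Lemma \ref{decay}. The sums converge because $u\in W^{m,\infty}$.

For small $r_0$ we have $\dv X=(2m+O(|x|))\rho_0\ge m\rho_0$ in $B_r$. By \eqref{Sbound},
\[
|S_X(u)-S_{\rho_0\eta_rx}(u)|\le Cr(F+E).
\]
Put $w=\eta_ru$. Since $\dv(\rho_0x)=2m\rho_0$, we have $2m\int\rho_0|w|\le\int\rho_0|x||\nabla w|$. By the Cauchy-Schwarz inequality, the terms in \eqref{two} that contain $f$ are therefore at most $C(F+E)^{1/2}$.

Now subtract $\theta$ times the second relation in \eqref{two} from the first. The remaining integrals over $B_{2r}\setminus B_r$ are bounded by $CE$, so
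\[
Q_0(w)+m\theta\int_{B_r}\rho_0G(u)\le CrF+CE+C(F+E)^{1/2}.
\]
By Corollary \ref{cor} the left side is at least $cF$. For small $r_0$ this proves \eqref{FE}.

\medskip
\noindent{\bf Step 3. Conclusion.} Let $x_0\in\pa\Omega$. By \eqref{glob} and \eqref{FE}, $F(x_0,r_0)\le C$. For $r\le r_0$ the function $u$ vanishes on a fixed fraction of $B_r(x_0)$. So Poincar\'e's inequality gives
\[
E(x_0,r)\le CF(x_0,r)\le C .
\]
Now let $x_1\in\Omega$ have distance $2r$ from $\pa\Omega$, and let $x_0$ be a nearest boundary point. If $4r\le r_0$, then \eqref{FE} gives
\[
|u(x_1)|^2\le CE(x_1,2r)+C\le CE(x_0,4r)+C\le C .
\]
If $4r>r_0$, we use \eqref{FE} at $x_1$ with radius $r_0/4$, together with \eqref{glob}. This proves Theorem \ref{T5}.\hfill$\Box$

\section{Appendix: Proof of Lemma \ref{nm}}

Fix $\xi>0$ and let $A(s)=\arg(s+i\xi)$ for $s\ge0$. This function is positive, decreasing and convex, with $A(0)=\pi/2$. We have
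\[
\Theta_{m,n}(\xi)=\sum_{j=0}^{m-1}\big[A(2j)-A(d+2j)\big],
\]
which increases with $d=n-2m$. So the admissible dimensions form an interval.

For $d=4$ the sum telescopes and is less than $A(0)+A(2)<\pi$. Thus $n_m\ge2m+4$. For $m=2$ the same bound holds for every $d$, so $n_2=\infty$. Letting first $d\to\infty$ and then $\xi\to\infty$ gives the limit $m\pi/2$. So $n_m<\infty$ for $m\ge3$.

For $d=5$, convexity gives $2A(2j+5)\le A(2j+4)+A(2j+6)$. Hence, for $m\ge3$,
\[
\Theta_{m,2m+5}(\xi)\ge A(0)+A(2)+\tfrac12A(4)-3A(2m).
\]
The right side exceeds $\pi$ if we take first $\xi$ and then $m$ large. Thus $n_m=2m+4$ for large $m$.

Finally let $m=3$. Then $0<\Theta_{3,n}<3\pi/2$, so $\Theta_{3,n}(\xi)<\pi$ if and only if $\operatorname{Im}P_0(i\xi)<0$. From $P_0(i\xi)=\prod_{j=0}^2\big(\xi^2+2j(d+2j)-id\xi\big)$ we compute
\[
-\operatorname{Im}P_0(i\xi)=d\xi\,\big[3\xi^4-(d^2-12d-40)\xi^2+8(d+2)(d+4)\big].
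\]
For $d=24$ the bracket is always positive, since $248^2=61504<69888=96\cdot26\cdot28$. For $d=25$ it changes sign, since $285^2=81225>75168=96\cdot27\cdot29$. Therefore $n_3=30$.\hfill$\Box$

\end{document}
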